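# Complete bounded embedded minimal hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a complete minimal surface that is properly embedded in the open unit ball of $\mathbb R^3$. We also construct a complete bounded embedded minimal hypersurface of $\mathbb R^{n+1}$ for every $n\ge3$. Thus Calabi's conjecture fails in every dimension, even for embeddings.

## 1. Introduction

Calabi [1] conjectured that a complete minimal hypersurface of $\mathbb R^{n+1}$ is unbounded. After work of Jorge and Xavier [2], Nadirashvili [3] disproved this for immersed surfaces in $\mathbb R^3$. A large theory of such immersions and their limit sets followed; see [4, 5, 6]. Two basic questions remained open.

*Can the surface be embedded?* Yau raised this question [7]. Colding and Minicozzi [8] ruled out finite topology. Meeks, Pérez and Ros [9] ruled out finite genus with countably many ends. Ferrer, Martín, Meeks and Nadirashvili conjectured that examples of infinite genus exist (see [6, 9]). Embedded examples were known only in higher codimension, for instance [10, 11].

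*What happens for $n\ge3$?* Here the conjecture was open even for immersions. Aryan and McWeeney [12] constructed complete embedded examples that are not proper. With Tinaglia [13], they proved properness of embedded hypersurfaces in $\mathbb R^4$ with bounded curvature and finite second $\mathbb Z_2$-Betti number.

We answer both questions.

**Theorem A.** *There is a complete connected minimal surface properly embedded in the open unit ball of $\mathbb R^3$. For every $n\ge3$ there is a complete, connected, bounded, embedded minimal hypersurface in $\mathbb R^{n+1}$.*

The proof also gives a Runge theorem for embedded minimal surfaces.

**Theorem B.** *Let $0<r<R\le\infty$. Let $\Sigma\subset\mathbb R^3$ be a compact embedded minimal surface with no boundary point in $\overline B_r$. Then there are complete minimal surfaces, possibly disconnected, which are properly embedded in $B_R$ and converge to $\Sigma$ in $B_r$, smoothly and with multiplicity one.*

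We do not prescribe the topology, and the finite genus conjecture of [9] is not affected.

**Method.** Kapouleas [14] announced a general theorem for removing double curves with Scherk surfaces, and suggested applying it to this problem. Triple points are a known obstacle. I know of no published proof of that theorem, so §3 proves the version needed here. It suffices for unions of embedded pieces attached to each other in a suitable order, since triple points then never have to be treated.

The main new step is in §4. We start with an embedded surface that is *not* minimal, and concentrate its mean curvature in tiny convex caps. Each cap is replaced by many catenoidal necks leading to minimal sheets tangent to the cap. Convexity keeps these sheets away from one another's attaching circles, which gives the required order. In §5 we use this to extend embedded minimal surfaces around obstacles.

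The Scherk gluing goes back to Kapouleas [15] and Traizet [16]. Our proof uses Whitham's averaging method and adapts the hemisphere decomposition of Montiel and Ros [17]. The neck analysis follows Mazzeo, Pacard and Pollack [18], and the use of many necks is inspired by Kapouleas's doublings [14]. The obstacles are a variant of the labyrinths in [2, 3, 10, 11].

## 2. Conventions

Fix $n\ge2$. On $\{y\in\mathbb R^3:y_3>-\Lambda\}$ we use the metric
$$g=(1+y_3/\Lambda)^{n-2}|dy|^2,$$
where the large constant $\Lambda$ is fixed in §5. For $n=2$ we use all of Euclidean $\mathbb R^3$. Minimality refers to $g$, while balls are Euclidean.

Vertical planes are minimal, so there are no closed minimal surfaces. Horizontal translations and dilations centred on $\{y_3=-\Lambda\}$ preserve minimality and directions. They generate a transitive group, whose elements we call *similarities*. For $n=2$, use translations.

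Until the final limit, a *surface* is compact and immersed, and each component has nonempty boundary. It may be disconnected or one-sided; functions then mean normal sections. A *minimal surface* is assumed to extend minimally a little past its boundary. We perturb on such an extension, so interior estimates apply. The Jacobi operator is $L=\Delta+|A|^2+\mathrm{Ric}(\nu,\nu)$, and $Q$ is the quadratic form of $-L$.

**Lemma 1.** *On a surface, any smooth second-order scalar elliptic operator is onto in Hölder and Sobolev spaces. On a minimal surface, the 1-jets of a Jacobi field at finitely many points can be prescribed. Every finite-dimensional space of Jacobi fields is tangent to a smooth family of minimal immersions.*

*Proof.* An element of the cokernel, extended by zero, solves the adjoint equation. It vanishes by unique continuation. For the map $u\mapsto(Lu,\text{jets})$, a cokernel element gives a distribution $w$ such that $Lw$ is a combination of Dirac masses and their first derivatives. By unique continuation, $w$ is supported at the given points. Then $Lw$ has order at least two unless $w=0$. The last claim is the implicit function theorem. ∎

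## 3. Removing double curves

**Theorem 2.** *Let $M$ be a minimal surface. Let $\gamma_1,\gamma_2\subset M$ be disjoint interior circles, or disjoint arcs ending transversally on $\partial M$. Suppose both map diffeomorphically onto one embedded curve $\gamma$, along which the two sheets are transverse. After an arbitrarily small shrinking of $M$, one can replace a neighbourhood of $\gamma_1\cup\gamma_2$ and perturb the rest to get a sequence of minimal surfaces such that:*

1. *away from $\gamma_1\cup\gamma_2$ they converge smoothly to $M$;*
2. *the replacement is embedded, and converges in Hausdorff distance to the image of the replaced part;*
3. *suitable rescalings at any interior point of $\gamma$ subconverge smoothly to a Scherk surface with wings parallel to the two sheets.*

In the closed case, shrink $M$ so that no nonzero Jacobi field vanishes on $\partial M$. This is possible by strict domain monotonicity of Dirichlet eigenvalues.

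### 3.1. The model

Let $e_1,e_2$ be independent unit vectors in a plane, and put $e_3=-e_1$, $e_4=-e_2$. Take the $\xi_1$-axis along $e_1+e_2$. The four vectors are then $(\pm\sqrt a,\pm\sqrt b)$ with $a+b=1$. Scherk's surface is
$$S:\quad a\cosh(\xi_1/\sqrt a)-b\cosh(\xi_2/\sqrt b)=\cos z .$$
It is embedded and minimal. It is invariant under $\xi\mapsto-\xi$ and under reflection in the planes $z\in\pi\mathbb Z$. Its four wings are graphs over the half-planes $\{(te_j,z)\}$, and their heights converge exponentially to constants as $t\to\infty$.

Let $\bar S$ be the quotient by $z\mapsto z+2\pi$. The Gauss map $\nu=(\nu_1,\nu_2,\nu_z)$ identifies $\bar S$ conformally with the sphere minus four equatorial points, and
$$L_S=\tfrac12|A_S|^2(\Delta_{S^2}+2).$$
Each half-period $k\pi\le z\le(k+1)\pi$ corresponds to a hemisphere.

Let $\mathcal P$ be the space of smooth functions on $\bar S$ which, on each wing, equal a polynomial in $t$ plus a decaying remainder. The remainder and all its derivatives are to be $O(e^{-ct})$ for every $c<1$.

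**Lemma 3.** *If $f\in\mathcal P$ and $\int f\nu_z=0$, then $f=L_SU$ for some $U\in\mathcal P$.*

*Proof.* By subtracting $L_S$ of cut-off polynomials, we may assume that $f$ decays. By using the cut-off function $t$ on two adjacent wings and Green's formula, we may also assume $\int f\nu_1=\int f\nu_2=0$. Neither step changes $\int f\nu_z$, because $\nu_z$ is a decaying Jacobi field. Now solve $(\Delta_{S^2}+2)U=2f/|A_S|^2$. The right side is in $L^p$ for all $p<2$. So $U$ is Hölder continuous with every exponent below one, which gives $U\in\mathcal P$. ∎

This solution operator can be chosen linear, smooth in the angle, and equivariant under $\xi\mapsto-\xi$. We fix such a choice.

### 3.2. Solutions to all orders

**Inner expansion.** Take the following data: a curve $\Gamma(s)$ near $\gamma$, independent unit normal fields $e_1(s),e_2(s)$, and a function $\lambda(s)>0$. Around a closed curve both $e_i$ may return with the opposite sign. This does not affect the construction.

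Let $S_s$ be the corresponding Scherk surfaces, let $(x,s)$ be Fermi coordinates about $\Gamma$, and let $\psi'=|\Gamma'|/\lambda$. Given functions $U(\cdot,s)$ on $\bar S_s$, consider the surfaces
$$\Sigma_\theta=\Big\{(x,s):\Big(\frac{x}{\varepsilon\lambda(s)},\frac{\psi(s)}\varepsilon+\theta\Big)\in\text{normal graph of }U(\cdot,s)\Big\},\qquad\theta\in\mathbb R/2\pi\mathbb Z .$$
On a defining function of $(\xi,z,s)$, the operators $\varepsilon\lambda\partial_x$ and $\varepsilon\lambda\partial_s$ act as
$$\partial_\xi\quad\text{and}\quad|\Gamma'|\partial_z+\varepsilon(\lambda\partial_s-\lambda'\xi\cdot\partial_\xi).$$
So $\varepsilon\lambda H$ is a function on the family $\bar S_s$, independent of $\theta$. It equals $L_SU$, plus terms with a factor $\varepsilon$, plus terms at least quadratic in $U$. Its Taylor coefficients preserve $\mathcal P$. Lemma 3 therefore gives, order by order, formal series $U=\sum_{k\ge1}\varepsilon^kU_k$ and $\beta=\sum_{k\ge1}\varepsilon^k\beta_k(s)$ with
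$$\varepsilon\lambda H=\beta\nu_z .$$
Each coefficient depends smoothly on finitely many derivatives of the data.

**The obstruction $\beta$.** Let $Y$ be the normal velocity of $\Sigma_\theta$ with respect to $\theta$. It equals $-\varepsilon\lambda(\nu_z+O(\varepsilon))\nu$ and decays along the wings. For a test function $\varphi(s)$, periodicity in $\theta$ gives
$$0=\int_0^{2\pi}\frac d{d\theta}\int_{\Sigma_\theta}\varphi\;d\theta=\int_0^{2\pi}\!\!\int_{\Sigma_\theta}\big(\langle\nabla\varphi,Y\rangle-\varphi\langle\vec H,Y\rangle\big)\,d\theta .$$
This holds to all orders: apply it to truncated series on $|x|\le\sqrt\varepsilon$, with the decaying terms cut off. The measure in the last integral is $\varepsilon\lambda|\Gamma'|(1+O(\varepsilon))\,d\mu_{\bar S}\,ds$. Hence $I\beta=\pm\varepsilon J'$ for formal series
$$I=\lambda|\Gamma'|\int_{\bar S_s}\nu_z^2+O(\varepsilon),\qquad J=\lambda^2\int_{\bar S_s}\nu_z^2+O(\varepsilon).$$
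In particular, $J\equiv1$ implies $\beta=0$.

**Matching.** Cut $M$ along $\gamma_1,\gamma_2$, and take the normal graph of $v=\sum_{k\ge1}\varepsilon^kv_k$ over the cut surface. Its four half-sheets are graphs $v^j(X,s)$ over the half-planes $x=Xe_j$. Let $P_j(t,s)$ be the polynomial part of the height of the $j$-th inner wing. We let the data be formal series too, and impose
$$H(v)=0,\quad v^j(0,s)=\varepsilon\lambda P_j(0,s),\quad\partial_Xv^j(0,s)=\partial_tP_j(0,s),\quad J=1.\tag{1}$$
At $\varepsilon=0$ this is solved by $v=0$, $\Gamma=\gamma$, the conormals $e_j$, and $\lambda=(\int\nu_z^2)^{-1/2}$.

The linearization at this solution is onto on smooth functions. Indeed, the matching conditions on the two sides of $\gamma_i$ prescribe the jumps of $v$ and of its conormal derivative. Choose a piecewise smooth function with these jumps. By Borel's lemma, choose its higher jumps so that the error in the Jacobi equation is smooth across $\gamma_i$. Remove this error by Lemma 1. The remaining matching conditions determine the variations of $\Gamma,e_1,e_2$, by transversality. The last equation determines the variation of $\lambda$. So (1) has a formal solution.

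Both $P_j$ and $v^j(\varepsilon\lambda t,s)/(\varepsilon\lambda)$ solve the formal minimal graph equation. At each order, that equation gives the second $t$-derivative in terms of lower orders. Their Cauchy data agree by (1), so they are equal.

Now truncate all series at a high order. Use the inner surface for bounded $t$. On the wings, replace $\varepsilon\lambda P_j$ by $v^j$, interpolating over a bounded range of $t$. Cut off the decaying terms before $X=\sqrt\varepsilon$. In the closed case, restrict to a sequence $\varepsilon\to0$ for which the total increment of $\psi/\varepsilon$ lies in $2\pi\mathbb Z$.

On a wing, the mean curvature is that of the outer graph plus a decaying term whose Taylor coefficients in $\varepsilon$ vanish to high order. Thus, for any prescribed $K\ge10$, we obtain surfaces $\Sigma=\Sigma_{\varepsilon,\theta}$ with
$$H=O(\varepsilon^K),\qquad LZ=O(\varepsilon^K),\qquad Z:=-\varepsilon^{-1}\langle Y,\nu\rangle.\tag{2}$$
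The same holds for any prescribed number of derivatives, including those in $\theta$. The second estimate is the $\theta$-derivative of the first.

### 3.3. The linear estimate

Cut the region $X\le\sqrt\varepsilon$ at the values $s_k$ where $\psi/\varepsilon+\theta\in\pi\mathbb Z$. This gives $O(1/\varepsilon)$ cells $C_k=\{s_k\le s\le s_{k+1}\}$. Call the rest of the surface $\Omega$. It converges smoothly to the cut surface.

Rescale $C_k$ by $1/(\varepsilon\lambda(s_k))$, and identify it with a half-period of $S_{s_k}$ truncated at $t\asymp\varepsilon^{-1/2}$. By construction:

- the metrics and the normals differ by $O(\varepsilon(1+t))$ in $C^1$;
- the potentials of the Jacobi operators differ by $O(\varepsilon e^{-t/2}+\varepsilon^2)$;
- $Z-\lambda(s_k)\nu_z=O(\varepsilon e^{-t/2})$ in $C^1$.

Put $\ell_k(u)=\int_{C_k}|A_S|^2u$, computed in the model. Then $|\ell_k(Z)|\ge c>0$.

**Lemma 4.** *In the closed case, suppose $u|_{\partial\Sigma}=0$ and $\ell_1(u)=0$. In the arc case, suppose $u$ vanishes on a fixed neighbourhood of $\partial\Sigma$. Then $\|u\|_{L^2}\le C\|Lu\|_{L^2}$, uniformly for small $\varepsilon$ and all $\theta$.*

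*Proof. Step 1: a positive subspace.* Suppose $\ell_k(p)=0$ for all $k$. On $C_k$ write $p=b_k\cdot(\nu_1,\nu_2)+w_k$, where $w_k$ is orthogonal to $1,\nu_1,\nu_2$ with weight $|A_S|^2$. Put $E_k=\int|\nabla w_k|^2$.

The Neumann spectrum of a hemisphere begins $0,2,2,6$, and the first three eigenfunctions are $1,\nu_1,\nu_2$. Truncation removes four shrinking half-discs, under which the Neumann spectrum converges. Hence $\int|A_S|^2w_k^2\le E_k/2$. Integrating along the wings, we find that the integral of $w_k^2$ over a cross-section at distance $t$ is at most $C(1+t)E_k$.

The functions $\nu_1,\nu_2$ are null for the model form, up to exponentially small terms at the truncated ends. The comparisons above therefore give $Q_{C_k}(p)\ge cE_k-C\varepsilon|b_k|^2$. Define
$$\|p\|_0^2=\varepsilon\sum|b_k|^2+\int_\Omega p^2,\qquad\|p\|_1^2=\|p\|_0^2+\sum E_k+\int_\Omega|\nabla p|^2.$$
Then
$$Q(p)\ge c\|p\|_1^2-C\|p\|_0^2,\qquad\|p\|_{L^2}\le C\|p\|_1.\tag{3}$$

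*Step 2: a negative complement.* Take numbers $c_k$, at least one of them zero, and put $d_k=c_k-c_{k-1}$. Then $|c|\le C\varepsilon^{-1}|d|$ in $\ell^2$. Let $\chi_k(s)$ rise from 0 to 1 within rescaled distance $\delta$ of $s_k$. Let $\phi$ equal $c_{k-1}+d_k\chi_k$ near $s_k$, and $c_k$ on the rest of $C_k$. Set
$$q=\phi Z+\sum d_k\zeta_k,$$
with $\zeta_k$ chosen as follows.

On the interface $s=s_k$ of the model, $\nu_z=0$ and $\partial_z\nu_z\ne0$. Choose a compactly supported $\eta$, within a quarter-period of the interface, with zero weighted mean on each side and $\int_{\rm interface}\eta\,\partial_z\nu_z=1$. Let $\zeta_k$ be $\kappa\lambda(s_k)\eta$ plus two bumps of size $O(\delta^2+\varepsilon)$. Choose the bumps so that $\ell_j(q)=c_j\ell_j(Z)$ for all $j$ and all $c$.

Integration by parts gives
$$Q(q,v)=\sum d_kI_k(v)-\int\phi vLZ,\qquad I_k(v)=\int(Z\nabla v-v\nabla Z)\cdot\nabla\chi_k+Q(\zeta_k,v).\tag{4}$$
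Up to $O(\varepsilon^K|c|^2)$, the form $Q(q)$ is therefore diagonal in $d$, with coefficients
$$\int Z^2|\nabla\chi_k|^2+2\int(Z\nabla\zeta_k-\zeta_k\nabla Z)\cdot\nabla\chi_k+Q(\zeta_k).$$
As $\varepsilon\to0$, this equals $\lambda(s_k)^2(-2\kappa+O(\kappa^2+\delta))+o(1)$. Fix $\kappa$ small, and then $\delta\ll\kappa$. We obtain
$$Q(q)\le-c|d|^2,\qquad\|q\|_{L^2}\le C\varepsilon|c|\le C|d|.\tag{5}$$

*Step 3: compactness.* Write $u=p+q$, using $c_k=\ell_k(u)/\ell_k(Z)$. If the lemma fails, there is a sequence with $\varepsilon\to0$, $\|p\|_1^2+|d|^2=1$ and $\|Lu\|_{L^2}\to0$. Then
$$Q(p)-Q(q)=Q(u,p-q)\to0.$$
By (3) and (5), $\|p\|_0$ stays away from zero.

A subsequence of $p|_\Omega$ converges weakly in $H^1$ to a function $p_\infty$ on the cut surface. The functions and their traces converge strongly in $L^2$. On the edges $X=\sqrt\varepsilon$, the $w_k$ have total squared $L^2$ norm at most $C\sqrt\varepsilon\sum E_k\to0$. The two sheets have independent normals, so the step function with values $b_k$ converges in $L^2(\gamma)$ to a normal field $b$. The four traces of $p_\infty$ are the components of $b$ normal to the sheets. Thus $p_\infty\in H^1_0(M)$ and $p_\infty\neq0$.

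Let $v$ be smooth and compactly supported in the interior of $M$. By transversality, $v$ is the normal component of a vector field $V$ which near $\gamma$ is a single ambient field, perpendicular to $\gamma$. Let $v_\varepsilon$ be the normal component of $V$ on $\Sigma$. We use three facts.

(a) $|Lv_\varepsilon|\le C(1+|A|)$. This follows from (2) and the variation of mean curvature under the flow of $V$.

(b) $Q(v_\varepsilon,v'_\varepsilon)\to Q_M(v,v')$ for any two such functions. Indeed, the integrand for the second variation of area along $V$ involves only $V$, its derivatives, the ambient curvature and the tangent plane. Also $\Sigma\setminus\Omega$ has area tending to zero. The terms containing $H$ are negligible by (2).

(c) $I_k(v_\varepsilon)=O(\varepsilon)$. Up to $O(\varepsilon)$, we may evaluate $I_k$ in the model on a translation Jacobi field. It vanishes on $\nu_z$ identically, and on $\nu_1,\nu_2$ by the symmetry $\xi\mapsto-\xi$.

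By (4) and (c), $Q(q,v_\varepsilon)=O(\sqrt\varepsilon)$. Hence $Q(p,v_\varepsilon)\to0$. Next take $v'$ close to $p_\infty$ in $H^1$. On the cells, $|A|\le C(1+\varepsilon^{-1}e^{-t/2})$. So the convergence of the $b_k$ and the bound $\varepsilon\sum E_k^{1/2}\le C\sqrt\varepsilon$ give
$$\limsup\int(1+|A|)\,|p-v'_\varepsilon|\le C\|p_\infty-v'\|_{H^1}.$$
Together with (a) and (b), this yields $Q_M(p_\infty,v)=0$. So $p_\infty$ is a nonzero Jacobi field. This contradicts nondegeneracy in the closed case and unique continuation in the arc case. ∎

### 3.4. Proof of Theorem 2

The surface $\Sigma$ has bounded geometry at scale $\varepsilon$. So the constants in the Schauder estimates, and in the quadratic estimates for $\mathcal N(u)=H(u)-H(0)-Lu$, are $O(\varepsilon^{-N})$ with $N$ independent of $K$. Take $K\gg N$.

*Arcs.* By duality, Lemma 4 gives a bounded right inverse $G$ of $L$ on $L^2$ of a slightly smaller domain. Let $\chi$ be a cutoff supported in that domain. The map $f\mapsto-\chi(H(0)+\mathcal N(Gf))$ is a contraction on the $C^{0,1/2}$ ball of radius $\varepsilon^{K-1}$. At its fixed point, the graph of $Gf$ is minimal where $\chi=1$.

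*Closed curves.* Here $\|Z\|_{L^2}^2\asymp\varepsilon$. For $u\perp Z$, apply Lemma 4 to $u-aZ$, where $\ell_1(u-aZ)=0$. Using (2), we get $\|u\|_{L^2}\le C\|Lu\|_{L^2}$. So the self-adjoint Dirichlet operator obtained by projecting $L$ to $Z^\perp$ is uniformly invertible. By contraction we solve
$$H(u_\theta)=\alpha(\theta)Z,\qquad u_\theta\perp Z,\qquad u_\theta|_{\partial\Sigma}=0.$$
The solution is smooth and periodic in $\theta$. It is $O(\varepsilon^{10})$ in $C^2$, and so is its $\theta$-derivative. The boundary does not depend on $\theta$, so the area of the graph has derivative
$$\pm\alpha(\theta)\big(\varepsilon\|Z\|_{L^2}^2+O(\varepsilon^{5})\big).$$
At a value of $\theta$ that maximizes the area, $\alpha(\theta)=0$.

In both cases the correction is a high power of $\varepsilon$. So properties 1–3 pass from $\Sigma$ to the exact solution. ∎

### 3.5. Layered surfaces

Call $M$ *layered* if it is a union of closed subsets $M_0,\dots,M_N$ such that, for every $j$:

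- the immersion is injective on $M_j$;
- no point of $M_j\cap(M_0\cup\dots\cup M_{j-1})$ has the same image as another point of $M_0\cup\dots\cup M_j$.

These conditions are open under $C^1$ perturbation. They allow triple points.

**Corollary 5.** *Let $M$ be a layered minimal surface with no boundary in a closed ball $\mathbb B$. In a slightly larger ball, $M$ is a Hausdorff limit of embedded minimal surfaces that have no boundary there. Away from the self-intersections of $M$, the convergence is smooth with multiplicity one.*

*Proof.* A double point of $M_0\cup M_1$ has one preimage in $M_0$ and one in $M_1$, and neither lies in any other piece. By Lemma 1 and parametric transversality, we may perturb so that all these double points are transverse. Restrict to a generic ball slightly larger than $\mathbb B$. The double points of $M_0\cup M_1$ then form finitely many disjoint embedded circles and arcs.

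Remove them one at a time by Theorem 2, shrinking the ball very slightly each time. That theorem allows other sheets to cross $\gamma$. The images of the attaching sets of $M_2,\dots,M_N$ miss these curves. So the result is layered, with $M_0\cup M_1$ replaced by one embedded piece. Now induct on $N$. ∎

## 4. Making an embedded surface minimal

Fix a closed ball $\mathbb B$ and a compact set $F\subset\mathbb B$. An embedded minimal surface is *admissible* if it misses $F$ and has no boundary in $\mathbb B$. A point $y$ is *available* if every plane through $y$ is tangent at $y$ to the interior of an admissible surface. Points outside $\mathbb B$ are available, by using small minimal discs.

**Lemma 6.** *Every point $y$ of an admissible surface is available.*

*Proof.* We may assume $y\in\mathbb B$. Fix a plane $\Pi$. By Lemma 1 there are two admissible surfaces through $y$ whose tangent planes differ from each other and from $\Pi$. Apply Corollary 5 to their disjoint union.

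The Gauss map of Scherk's surface is a local diffeomorphism that omits only the normals of the wings. By property 3 of Theorem 2, the resulting surfaces have tangent planes parallel to $\Pi$ at points tending to $y$. These surfaces stay a fixed distance from $F$, and their boundaries stay a fixed distance from $\mathbb B$. A small similarity finishes the proof. ∎

**Proposition 7.** *Let $W$ be a smooth embedded surface with no boundary in $\mathbb B$. Suppose every point in the support of its mean curvature is available. Then there are embedded minimal surfaces $W_k$, with no boundary in a fixed larger ball, such that:*

- *$W_k\to W$ smoothly, with multiplicity one, on a fixed neighbourhood of $F$;*
- *every point of $W\cap\mathbb B$ is a limit of points of $W_k$.*

### 4.1. Concentrating the mean curvature

In this subsection $W$ is a $C^{1,1}$ immersed surface, and $D$ is a finite disjoint union of smooth closed discs in its interior. Assume that $W$ is smooth up to $\partial D$ from both sides, is minimal off $D$, and has $H\ne0$ on $D$.

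Extend $D$ smoothly. Let $x$ be isothermal coordinates on the extension, and let $z$ be the signed distance from it. For a graph $z=u(x)$, a multiple of the mean curvature is
$$\mathcal M(u)=a^{ij}(x,u,\nabla u)u_{ij}+b(x,u,\nabla u),$$
where
$$a^{ij}-\delta^{ij},\ \ b+k(x)=O(|u|+|\nabla u|^2).\tag{6}$$
Choose the sign of $z$ so that $k>0$. Near $D$, the surface $W$ is the graph of a $C^{1,1}$ function $u_0$ that vanishes on $D$, and $\mathcal M(u_0)=-k1_D$. Extend this notation to all of $W$, using a smooth reference surface and a transverse field.

Let $\mathcal C\supset\partial D$ be a finite union of compact smooth curves. For small $h$, let $x_i$ be the points of $h\mathbb Z^2\cap D$ at distance at least $2h$ from $\mathcal C$. Let $E_i$ be their Voronoi cells in $D$.

A disc of radius $\rho\ge h$ contains only $O(\rho/h)$ lattice points within $O(h)$ of $\mathcal C$. It follows that $\operatorname{diam}E_i\le Ch$. Moreover $E_i$ is the lattice square centred at $x_i$, except within distance $Ch$ of $\mathcal C$. Put $m_i=\int_{E_i}k\asymp h^2$.

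Fix $0<\kappa\le1/16$. Let $\varphi_i$ be a standard radial bump of mass one on $B(x_i,\kappa h)$. Consider sources $f=\sum(m_i\varphi_i+e_i)$, where
$$\operatorname{supp}e_i\subset\overline B(x_i,h/8),\qquad|e_i|+h|\nabla e_i|\le h^{1/4},\qquad\int e_i=0.\tag{7}$$
Let $v$ be the logarithmic potential with $\Delta v=k1_D-f$, taken for each disc separately and cut off at a fixed distance from it.

**Lemma 8.** *For small $h$, the equation $\mathcal M(u)=-f$ has a solution on $W$, continuous in $f$, with*
$$\|u-u_0-v\|_{W^{2,4}}\le Ch^{5/4},\qquad|u-u_0|\le Ch^{5/4},\qquad|\nabla(u-u_0)|\le Ch .$$

*Proof.* The function $k1_{E_i}-m_i\varphi_i-e_i$ is bounded and has mass zero. Its first moment has size $\delta_i=O(h^{13/4})$ for square cells, and $\delta_i=O(h^3)$ for the others. Put $\rho_i=h+|x-x_i|$. The potential of this function is $O(\delta_i\rho_i^{-1}+h^4\rho_i^{-2})$, with gradient $O(\delta_i\rho_i^{-2}+h^4\rho_i^{-3})$. Summing, and using the Calderón–Zygmund inequality, gives
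$$|v|\le Ch^{5/4},\qquad|\nabla v|\le Ch,\qquad\|\nabla^2v\|_{L^4}\le C.\tag{8}$$

Let $d$ be the distance to $D$. Then $|u_0|+|\nabla u_0|^2\le Cd^2$. Since the potential is harmonic off $D$, we have $d|\nabla v|+d^2|\nabla^2v|\le Ch^{5/4}$. Now (6) gives
$$\|\mathcal M(u_0+v)+f\|_{L^4}\le Ch^{5/4}.$$

The operator $\mathcal M'(u_0):W^{2,4}\to L^4$ has a right inverse $G$. Indeed, a cokernel element vanishes off $D$ by unique continuation. It then solves the adjoint equation for a smooth extension of the coefficients from $D$, so it vanishes everywhere.

By the same bounds, $\mathcal M'(u_0+v)G=I+\mathcal K+o(1)$ in operator norm. Here $\mathcal Kf'=q_h\,Gf'$ and $q_h=\partial_ua^{ij}(x,u_0,\nabla u_0)v_{ij}$. By (8), $q_h\to0$ weakly in $L^4$. Since $G:L^4\to C^0$ is compact, $\|\mathcal K^2\|\to0$. Hence $(I+\mathcal K)^{-1}=(I-\mathcal K)(I-\mathcal K^2)^{-1}$ is uniformly bounded. The second derivative of $\mathcal M$ is also uniformly bounded, so the contraction principle applies. ∎

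### 4.2. One neck

Put $r=h/4$ and $\xi=(x-x_i)/r$. Let $P$ denote harmonic extension from the unit circle. Call the Fourier modes $0,\pm1$ *low*.

**Lemma 9.** *Let $\mu$ range over a compact subset of $(0,\infty)$. Let $z_0/r\in\mathbb R$, $\sigma\in\mathbb R^2$ and $\psi_\pm\in C^{2,1/2}(S^1)$ be bounded, with $\psi_\pm$ having no low modes. For small $r$ there is an embedded minimal annulus over $|\xi|\le1$, of diameter $O(r)$ and continuous in these parameters. Over $\frac14\le|\xi|\le1$ it consists of the two graphs*
$$z_0\pm T+r^2\Big(\pm\mu\log|\xi|+\sigma\cdot\xi+\tfrac14k(x_i)|\xi|^2+P\psi_\pm+\eta_\pm\Big).\tag{9}$$
*Here $T=T(\mu)=\mu r^2\log(1/r)+O(r^2)$ and $\|\eta_\pm\|_{C^{2,1/2}}\le Cr^{1/2}$. On $|\xi|=1$, the functions $\eta_\pm$ have only low modes.*

*Proof.* After a translation and a constant dilation of $x$, assume $x_i=0$ and that $g$ is Euclidean at the origin. Put $\tau=\mu r^2$, $R=r/\tau$ and $T=\tau\log2R$. Start with the catenoid
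$$(\tau\cosh t\,e^{i\vartheta},\,z_0+\tau t),\qquad\cosh t\le R.$$
Apply the horizontal linear map $I+O(r)$ that makes it a catenoid for the constant metric $g(0,z_0)$. Cut this map off to the identity across the zone $R/10\le\cosh t\le R/5$. Then displace the surface by $\tau w$, along a field that is the unit normal before this zone and $\pm\partial_z$ after it.

After multiplication by $\tau\cosh^2t$, the minimal surface equation is
$$\mathcal Lw=k(0)\tau\sinh t\cosh t+E(w),\qquad\mathcal L=\partial_t^2+\partial_\vartheta^2+2\cosh^{-2}t .$$
Write $[w]$ for the local $C^{2,1/2}$ norm. The local $C^{0,1/2}$ norm of $E(w)$ is at most
$$C\big(\tau\cosh t+r1_{\{\cosh t\ge R/30\}}\big)(1+[w])+C[w]^2/\cosh t,$$
and the corresponding Lipschitz bound holds. The three contributions come from the variation of $g$, the cutoff, and the nonlinear terms.

Use norms with the weight $(R/\cosh t)^{3/2}$. Then $\mathcal L$ has a uniformly bounded right inverse whose boundary values have only low modes. For the low modes, solve the ODE from $t=0$; homogeneous solutions grow at most like $\cosh t$. For the rest, solve the Dirichlet problem, using $\cosh^{3/2}t$ as a barrier for the $L^2(d\vartheta)$ norm.

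Let $w_\psi$ be harmonic on the cylinder, with boundary values $\pm\psi_\pm/\mu$. Put
$$w_0=\tfrac14k(0)\tau\sinh t\cosh t+r\Big(\sinh t+\frac t{\cosh t}\Big)\sigma\cdot e^{i\vartheta}+w_\psi .$$
The middle term is a Jacobi field, and $[w_0]\le C\cosh t/R$. So $w_0$ solves the equation up to $O(r^{1/2})$ in the weighted norm. On the unit ball about $w_0$, the map $E$ has Lipschitz constant $O(r)$. Contraction gives a solution $w=w_0+O(r^{1/2})$, and hence (9).

The perturbation tends to zero on the core of the catenoid. It stays bounded where the two halves are far apart. So the annulus is embedded. ∎

### 4.3. Proof of Proposition 7

By availability, Lemma 1 and compactness, there are finitely many smooth compact families of admissible surfaces with the following property. Each family is parametrized by a closed neighbourhood in the space of pairs (point, plane), and its members are tangent to their parameters. The interiors of these neighbourhoods cover the tangent planes of $W$ along $\operatorname{supp}H$. All members stay a fixed distance from $F$, and their boundaries stay a fixed distance from $\mathbb B$.

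A *cap* is a smooth closed disc $D$ that continues a minimal surface in a $C^1$ way across one of its boundary circles. Call it *good* if:

- its tangent planes lie in the interior of one parameter set;
- for each $y\in D$, the member $A_y$ tangent to $D$ at $y$ meets $D$ only at $y$;
- the second fundamental forms of $A_y$ and $D$ at $y$ differ by a definite form.

A good cap has $H\ne0$. If the minimal surface is perturbed slightly in $C^\infty$, it has a good cap close to the old one.

**Step 1: a minimal surface with good caps.** Choose a finite disjoint union $D$ of closed discs in $\{H\ne0\}$ so that $\|H\|_{L^4(W\setminus D)}$ is as small as we like. By Lemma 1 and the implicit function theorem, there is a $W^{2,4}$-close graph over $W$ with mean curvature $1_DH$. It is smooth up to $\partial D$ from both sides. To see this, take difference quotients along $\partial D$, and recover the normal derivatives from the equation.

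Apply Lemma 8 to this surface, with $\mathcal C=\partial D$ and $e_i=0$. Write $x=x_i+h\zeta$. On $2\kappa\le|\zeta|\le4\kappa$, Lemma 8 and interior estimates give
$$h^{-2}u=\text{const}-\mu_i\log|\zeta|+G_i(\zeta)+o(1)$$
smoothly as $h\to0$, where $\mu_i=m_i/(2\pi h^2)\asymp1$. Here $G_i$ is the regular part of $h^{-2}v$, and $\Delta G_i=k$ on $|\zeta|\le1/2$. By Newton's theorem, $v$ does not depend on $\kappa$ outside the bumps. So (8) gives $|\nabla^2G_i|\le C$ on $|\zeta|\le1/4$, with $C$ independent of $\kappa$.

Remove the discs $|\zeta|<3\kappa$. What remains is minimal. To cap each hole, replace $-\log|\zeta|$ by the paraboloid $\text{const}-|\zeta|^2/(18\kappa^2)$ that matches it to first order, and cut off the $o(1)$ term. The cap has Hessian at most $C-c\kappa^{-2}$. Its diameter and slope tend to zero with $h$.

Near their points of tangency, our admissible surfaces are single graphs of uniform size and bounded curvature. So all caps are good if we take $\kappa$ small and then $h$ small. We have obtained a minimal surface $M_0$ with good caps. Its union with the caps is embedded and $C^1$-close to $W$.

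**Step 2: replacing a cap by necks.** We remove the caps one at a time, keeping the following property:

> $M=M_0\cup M_1\cup\dots\cup M_N$ is minimal, and it is layered when the remaining good caps are included in $M_0$. Each $M_j$ with $j\ge1$ is attached to $M_0$ along one circle, and lies close to a member of our families.

Let $D$ be the next cap. By Lemma 1, we may make $M_1,\dots,M_N$ transverse to $\partial D$. After perturbing the interior of the cap, they are transverse to $D$. We use §4.1 for $M\cup D$, with $\kappa=1/16$. Let $\mathcal C$ consist of $\partial D$ and the curves where these pieces meet $D$.

Let $A_i$ be the member of the family tangent to $D$ at $x_i$. Over a disc of fixed radius about $x_i$, it is the graph of a function $a_i$ with
$$c|x-x_i|^2\le a_i\le C|x-x_i|^2.\tag{10}$$
The rest of $A_i$ stays a fixed distance from $D$.

We join every $A_i$ to the surface by a neck, using one fixed point argument. Let $\pi(u)$ be the affine function of $\xi$ that has the same low modes as $u$ on $|\xi|=1$. For each $i$ the unknowns are:

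- a function $e_i$ satisfying (7);
- a function $e_i^+$ satisfying the first two conditions of (7);
- a number $\mu_i$ with $|\mu_i-m_i/(2\pi r^2)|\le h^{1/4}$;
- affine functions $\alpha_i^\pm$ of $\xi$, with coefficients of size at most 1.

These form a closed bounded convex set, with the $C^1$ topology on the functions. We define a map of this set to itself.

*The lower sheet.* Let $u_-$ be the solution given by Lemma 8. For each $i$, define $z_0$ and $\sigma$ by the equation with the minus sign in
$$\pi(u_\pm)=z_0\pm T(\mu_i)+r^2\big(\sigma\cdot\xi+\tfrac14k(x_i)+\alpha_i^\pm\big).\tag{11}$$
Then $z_0=O(h^{5/4})$ and $\sigma=O(1)$.

*The upper sheets.* On $A_i$, solve $\mathcal M(u_+)=2\pi\mu_ir^2\varphi_i+e_i^+$, together with the equation with the plus sign in (11). To do so, add to $a_i$ the cut-off logarithmic potential of the source. This potential is $O(h^2\log(1/h))$, has gradient $O(h)$, and tends to zero in $W^{2,4}$. By (6) and (10), the remaining error in the equation is $O(h^2\log(1/h))$ in $L^4$. The remaining error in (11) is an affine function of $x$ with coefficients $O(h)$.

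As $h\to0$, the coefficients of $\pi$ in the variable $x$ converge to the 1-jet at $x_i$, as functionals on $W^{2,4}$. So Lemma 1 gives a uniform right inverse. Contraction gives a solution with
$$|\nabla(u_+-a_i)|\le Ch.\tag{12}$$

*The necks.* By the gradient bounds and interior estimates, the functions $r^{-2}(u_\pm-\pi(u_\pm))$ are bounded in $C^{2,3/4}(|\xi|\le1)$. Let $\psi_\pm$ be their boundary values, and take the neck of Lemma 9.

Extend its two graphs (9) to functions $\tilde u_\pm$ on the whole disc $|\xi|\le1$. To do this, mollify $\log|\xi|$ with the radial bump, and cut off $\eta_\pm$ in $\frac13\le|\xi|\le\frac12$. The functions $f_\pm=\pm\mathcal M(\tilde u_\pm)$ are supported in $|\xi|\le\frac12$. By (6), (9) and interior estimates,
$$f_\pm=2\pi\mu_ir^2\varphi_i+O(h^{1/2})\quad\text{in }C^2\text{ with respect to }\xi.\tag{13}$$

*The map.* Define the new unknowns by
$$e_i\leftarrow f_--\Big(\int f_-\Big)\varphi_i,\qquad e_i^+\leftarrow f_+-2\pi\mu_ir^2\varphi_i,$$
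$$\mu_i\leftarrow\mu_i+\frac{m_i-\int f_-}{2\pi r^2},\qquad\alpha_i^\pm\leftarrow\pi(\eta_\pm).$$
By (13) and Lemma 9, this is a continuous compact self-map for small $h$. Schauder's theorem gives a fixed point.

At the fixed point, $u_\pm$ and $\tilde u_\pm$ have the same boundary values on each disc $|\xi|\le1$, and $\mathcal M(u_\pm)=\mathcal M(\tilde u_\pm)$. Their difference solves a linear elliptic equation with bounded coefficients on a disc of radius $r$. It vanishes by the maximum principle for small domains. So we may delete these discs from both sheets and insert the necks. The result is a smooth minimal surface.

**Step 3: the new surface is layered.** The new $M_0$ is the perturbation of $M_0\cup D$, with the discs deleted. Each new piece consists of a neck and the rest of the perturbed $A_i$. It is embedded. It is attached along the circle $c_i$, the graph of $u_-$ over $|x-x_i|=r$. The old layering conditions persist by openness, and so do the other good caps. It remains to see that no other sheet meets any $c_i$.

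The new $M_0$, with the remaining caps, is embedded, so it causes no problem.

Consider the old pieces. The circles $|x-x_i|=r$ in $D$ are at distance at least $h$ from $\mathcal C$. By transversality they are at distance at least $ch$ from the old pieces. These circles and pieces have moved by only $O(h^{5/4})$.

Consider the new pieces. The necks lie over disjoint discs. By (11) and the gradient bounds, $u_+(x_i)-u_-(x_i)\ge2T-Ch^2$. For $x\in D$ in the graphical region of $A_i$, put $\rho=|x-x_i|$. Then (10), (12) and Lemma 8 give
$$u_+(x)-u_-(x)\ \ge\ ch^2\log(1/h)+c\rho^2-Ch\rho-Ch^2\ >\ 0$$
for small $h$. So the perturbed $A_i$ misses every $c_j$. This proves the layering.

**Step 4: conclusion.** After finitely many repetitions, no caps remain. Every perturbation can be made as small as we like. So the pieces $M_j$ with $j\ge1$, and with them all self-intersections, avoid a fixed neighbourhood of $F$. The piece $M_0$ is $C^1$-close to $W$ minus arbitrarily small disjoint discs. Near $F$ both surfaces are minimal, so they are smoothly close there. Corollary 5 completes the proof. ∎

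## 5. Proofs of Theorems A and B

As $\Lambda\to\infty$, the metric $g$ tends to the Euclidean metric on compact sets. We perturb flat discs of radius 4 by the implicit function theorem, and fix $\Lambda$ so that the following holds. For every $|x|\le1$ and every unit vector $e$, there is an embedded minimal disc through $x$, with no boundary in $\overline B_1$, on which $|(y-x)\cdot e|\le|y-x|^2/100$.

For $0<|x-o|\le2$, let $D(x,o)$ be this disc with $e$ parallel to $x-o$. Its points $y$ satisfy
$$\tfrac{24}{25}|y-x|^2\le|y-o|^2-|x-o|^2\le\tfrac{26}{25}|y-x|^2.\tag{14}$$

**Lemma 10.** *Let $0<R<R'\le1$, and define $\ell>0$ by $R'^2=R^2+25\ell^2$. Let $\mathcal E\subset\partial B_{R'}$ be $8\ell$-separated, possibly empty. Let $\Sigma$ be an embedded minimal surface with no boundary in $\overline B_R$. Then there are embedded minimal surfaces, with no boundary in $\overline B_{R'}$, which converge to $\Sigma$ smoothly with multiplicity one near $\overline B_R$ and miss the sets*
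$$\{y\in\partial B_{R'}:|y-p|\le\ell\},\qquad p\in\mathcal E.\tag{15}$$

*Proof.* Put $\mathbb B=\overline B_{R'}$ and
$$K_p=\{y\in\mathbb B:|y-2p|^2\le R'^2+2\ell^2\},$$
$$N_p=\{y:|y-p|<2\ell,\ |y-2p|^2<R'^2+3\ell^2\}.$$
We use the identity
$$|y|^2+|y-2p|^2=2|y-p|^2+2R'^2.\tag{16}$$
It shows that the convex body $K_p$ contains the set (15) and lies in $\overline B(p,\ell)$. The sets $N_p$ are disjoint neighbourhoods of the $K_p$, and they miss $\overline B_R$. Let $F=\overline B_R\cup\bigcup K_p$. We claim that every point of $\mathbb B\setminus F$ is available.

First let $x\in\mathbb B\cap N_p\setminus K_p$. By (14), $D(x,2p)$ misses $K_p$. Its points satisfy $|y-x|^2\le\frac54|y-p|^2+20\ell^2$. So (14) and (16) give
$$|y|^2\ge R'^2+\tfrac7{10}|y-p|^2-24\ell^2.$$
Thus the disc misses $\overline B_R$, and its part in $\mathbb B$ lies within $6\ell$ of $p$. It is admissible, so $x$ is available by Lemma 6.

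Next, any embedded surface can be pushed off $K_p$ by a diffeomorphism compactly supported in $N_p$. Indeed, choose such a diffeomorphism that shrinks $K_p$ into a small ball missing the surface, and use its inverse.

Now let $x\in\mathbb B\setminus F$ lie in no $N_p$. The disc $D(x,0)$ misses $\overline B_R$ by (14). Push it off all the $K_p$. The result contains $x$ and misses $F$. Its mean curvature is supported in $\bigcup(N_p\setminus K_p)$, which consists of available points. Proposition 7, followed by a small similarity, gives an admissible surface through $x$. By Lemma 6, the claim is proved.

Finally, cut $\Sigma$ along a transverse sphere slightly larger than $\partial B_R$. Continue it radially past $\partial\mathbb B$, smooth the corner, and push the result off the $K_p$. This embedded surface has mean curvature supported outside $F$. Apply Proposition 7. ∎

**The iteration.** Let $0<r<1$, and let $\Sigma_0$ be an embedded minimal surface with no boundary in $\overline B_r$. By a packing argument there is an integer $m=m(r)$ with the following property. For any $\ell>0$, a maximal $\ell/2$-separated subset of the unit sphere splits into $m$ subsets, each $8\ell/r$-separated.

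Put $\ell_k=c/k$, with $c$ chosen so that $25m\sum\ell_k^2=1-r^2$. Define radii $r=R_0<R_1<\cdots$ in consecutive blocks of $m$ steps, with $R_j^2=R_{j-1}^2+25\ell_k^2$ in block $k$. Then $R_j\to1$. At the $m$ steps of block $k$, take as $\mathcal E$ the $m$ subsets for $\ell=\ell_k$, each scaled to the current sphere.

Lemma 10 gives successive embedded minimal surfaces $\Sigma_j$ with no boundary in $\overline B_{R_j}$. Choose each approximation so close, in $C^j$, that the total later change near $\overline B_{R_j}$ is a small normal graph over $\Sigma_j$. We require this graph to be embedded and to miss all the sets (15) used so far. The $\Sigma_j$ then converge smoothly, with multiplicity one, on compact subsets of $B_1$. The limit $\Sigma$ is minimal and properly embedded in $B_1$. It misses all the sets (15), and it is as close to $\Sigma_0$ in $B_r$ as we like.

**Completeness.** Consider a path in $\Sigma$ that crosses the shell of block $k$, starting at a point with radial direction $e$. Some point $e'$ of the maximal $\ell_k/2$-separated set satisfies $|e-e'|\le\ell_k/2$. When the path meets the sphere on which $e'$ was used, its radial direction is more than $\ell_k$ away from $e'$. So the path has length at least $r\ell_k/2$.

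By properness, a divergent path in $\Sigma$ crosses all but finitely many of these shells. Since $\sum\ell_k=\infty$, it has infinite Euclidean length. So $\Sigma$ is complete.

**Conclusion.** For $n=2$, scaling gives Theorem B when $R<\infty$. For $R=\infty$, use rescaled versions of Lemma 10, with $\mathcal E=\emptyset$ and radii tending to infinity. The limit is properly embedded in $\mathbb R^3$, hence complete.

For Theorem A, start with a minimal disc through the origin, and let $\Sigma$ be one component of the limit. This settles $n=2$. For $n\ge3$, put
$$\widehat\Sigma=\{(y_1,y_2,(\Lambda+y_3)\omega):y\in\Sigma,\ \omega\in S^{n-2}\}\subset\mathbb R^2\times\mathbb R^{n-1}.$$
This is a bounded, connected, embedded hypersurface. Its metric is $|dy|^2|_\Sigma+(\Lambda+y_3)^2d\omega^2$, which is complete.

The volume of a rotationally invariant hypersurface is a constant multiple of $\int(\Lambda+y_3)^{n-2}dA$, and hence of the $g$-area of its profile. So $\widehat\Sigma$ is stationary under invariant variations. Its mean curvature is itself invariant, so it vanishes. ∎
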